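\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks = true, citecolor = black]{hyperref}

\title[Assouad's theorem without snowflaking]{Assouad's theorem without snowflaking, and Heisenberg groups in spaces of type $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
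\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Assouad's theorem embeds every doubling metric space in a Euclidean space, but only after the metric has been raised to a power smaller than one. We prove that the original metric of every doubling space embeds bi-Lipschitzly in a Banach space of type $2$ and cotype $2 + \epsilon$, and also in one of type $2 - \epsilon$ and cotype $2$. This covers the Heisenberg groups and all groups of polynomial growth.

As an application, we show that a Banach space is superreflexive if and only if its quotients satisfy a vertical vs.\ horizontal Poincar\'e inequality on the Heisenberg group. In the opposite case, its quotients contain all finite metric spaces of a given doubling constant with bounded distortion.
\end{abstract}

\maketitle

\section{Introduction}

Some terminology is needed before the results can be stated. All Banach spaces are real. In a metric space $(M,d)$, we write $B(x,r)$ for the closed ball, and $d_{z} := d(\cdot,z)$. For an integer $\lambda \geq 2$, the space $M$ is \emph{$\lambda$-doubling} if, for all $r > 0$, every subset of diameter at most $2r$ is a union of $\lambda$ sets of diameter at most $r$. This property passes to subsets. We say that $M$ \emph{embeds in a Banach space $X$ with distortion $D$} if there is a map $f \colon M \to X$ with
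\begin{displaymath} d(x,y) \leq \|f(x) - f(y)\| \leq D \, d(x,y), \qquad x,y \in M. \end{displaymath}
The space $X$ has \emph{type} $p \in [1,2]$, respectively \emph{cotype} $q \in [2,\infty)$, if
\begin{displaymath} \Big( \E \Big\| \sum \epsilon_{i}x_{i} \Big\|^{2} \Big)^{1/2} \lesssim \Big( \sum \|x_{i}\|^{p} \Big)^{1/p}, \quad \text{respectively} \quad \Big( \sum \|x_{i}\|^{q} \Big)^{1/q} \lesssim \Big( \E \Big\| \sum \epsilon_{i}x_{i} \Big\|^{2} \Big)^{1/2}, \end{displaymath}
for all finite sequences in $X$, where the $\epsilon_{i}$ are independent random signs. The basic example of a doubling space in this paper is the Heisenberg group $\He^{n} = (\R^{2n} \times \R,\cdot)$ with the Kor\'anyi metric. Its horizontal gradient is denoted by $\nabla_{\He}$, and its central elements by $(\mathbf{0},t)$.

Our main theorem is the following.

\begin{thm}\label{main} Let $1 < q < \infty$, $q \neq 2$. There is a Banach space $X$ of type $\min\{q,2\}$ and cotype $\max\{q,2\}$ in which every $\lambda$-doubling metric space embeds, with distortion depending only on $\lambda$. \end{thm}

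Assouad \cite{As} proved that the ``snowflake'' $(M,d^{\alpha})$ of a doubling space embeds in a Euclidean space whenever $0 < \alpha < 1$. The Heisenberg group is the standard obstacle at $\alpha = 1$. By Pansu's differentiation theorem \cite{Pa}, it embeds in no Euclidean space, as observed by Semmes \cite{Se}. It also embeds in no space with the Radon--Nikod\'ym property, by work of Cheeger--Kleiner \cite{CK1} and Lee--Naor \cite{LeN}, and it does not embed in $L^{1}$, by Cheeger--Kleiner \cite{CK2}. In view of these results, one might expect that type or cotype already prevents an embedding. Theorem \ref{main} shows that this is not so, for $\He^{n}$ or for any other doubling space. We are not aware of an earlier embedding of even $\He^{1}$ in a space of finite cotype.

The restriction $q \neq 2$ is necessary: a space of type $2$ and cotype $2$ is isomorphic to a Hilbert space \cite{Kw}, so it does not contain $\He^{1}$. For the same kind of reason, $X$ cannot be reflexive. It turns out that the failure of superreflexivity is all that the construction needs. (A space $Y$ is \emph{superreflexive} if every Banach space finitely representable in $Y$ is reflexive.) We will deduce Theorem \ref{main} from the next statement.

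\begin{thm}\label{mainGeneral} Let $Y$ be a Banach space which is not superreflexive. Then every finite $\lambda$-doubling metric space embeds in a finite-dimensional quotient of $Y$ with distortion
\begin{displaymath} D(\lambda) := 2 \cdot 10^{7} \, \lambda^{6} \, 4^{N}, \qquad \text{where } N := 40^{\lambda^{7}} + 1. \end{displaymath}
\end{thm}

\begin{remark} Theorem \ref{main} is obtained by taking for $Y$ one of the non-reflexive spaces of Pisier and Xu \cite{PX}; the first non-reflexive space of type $2$ is due to James \cite{Ja}. No effort has been made to optimise $D(\lambda)$. \end{remark}

\begin{remark} The closest earlier results are those of Bourgain \cite{Bo} on binary trees, Johnson--Schechtman \cite{JS} on diamond and Laakso graphs, and Ostrovskii--Randrianantoanina \cite{OR} on multibranching diamonds. These particular families embed uniformly in every non-superreflexive space $Y$, with no need for quotients. In Theorem \ref{mainGeneral} the quotients cannot be omitted, as the example $Y = L^{1}$ shows \cite{CK2}. \end{remark}

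\subsection{Extensions and applications} In Section \ref{extensions} we show that for Carnot groups, and for finitely generated groups of polynomial growth, the embedding can be chosen to be an orbit of an affine isometric action. The finitely generated groups also embed in a separable \emph{reflexive} space with the type and cotype of Theorem \ref{main}.

The question that led to this paper concerns Dorronsoro's theorem. F\"assler and Orponen \cite{FO} proved that a real-valued Sobolev function on $\He^{n}$ is close, at most places and scales, to affine functions which ignore the last variable; see \cite{CLY,AY} for later uses of this result. They deduced from it real-valued cases of the vertical vs.\ horizontal Poincar\'e inequalities of Austin--Naor--Tessera \cite{ANT} and Lafforgue--Naor \cite{LN}. Inequalities of this kind are known for uniformly convex targets \cite{LN,Ry} and for $L^{1}$ \cite{NY}, and one would like to know which property of the target is responsible. Section \ref{HvsVSection} gives an answer. No assumption on type and cotype suffices, apart from the Hilbertian one. Among properties inherited by quotients, superreflexivity is exactly what is needed for a vertical vs.\ horizontal inequality.

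Let us finally describe the proof of Theorem \ref{mainGeneral}. As in \cite{As}, points are separated by cones $(r - d_{a})_{+}$ placed at all scales and locations. The difficulty is that cones from arbitrarily many scales are active near a given point. We modify them so that, locally, all the coarser ones are combinations of the distances to just $N$ points, called \emph{landmarks}. Seen from a small ball, two of the $N$ landmarks always look alike, so one of them can be traded for the centre of that ball. The trade is made by a pointwise minimum. It leaves a crease, but no transition layer in which errors could accumulate, and creases can be avoided by choosing radii at random. This is done in Section \ref{treeSection}. In Section \ref{testSection} we show that the trades are governed by triangular matrices of norm one, which keeps the Lipschitz constants bounded. In Section \ref{finiteSection}, randomised rounding converts these matrices into a family of intervals. Such a family can be placed in any non-superreflexive space, by a lemma from Section \ref{s:prelim}.

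Several ingredients come from elsewhere. The coloured nets are Assouad's, and the random radii are borrowed from the theory of random partitions, see \cite{GKL}. The use of doubling to force coincidences among many Lipschitz functions goes back to Cheeger \cite{Ch}. Ordering a tree so that its subtrees become intervals is an idea of Bourgain \cite{Bo}, and Brunel--Sucheston sequences were used for metric embeddings in \cite{OR}.

\section{Preliminaries}\label{s:prelim}

Until the end of Section \ref{finiteSection}, $M$ is a finite $\lambda$-doubling space with at least two points, and $N = 40^{\lambda^{7}} + 1$. The doubling condition enters only through the next two lemmas.

\begin{lemma}\label{netLemma} For every $r > 0$ there is a set $\calN \subset M$, divided into $\lambda^{6}$ possibly empty classes, such that every point of $M$ is within distance $r$ of $\calN$, and distinct points in the same class are more than $30r$ apart. \end{lemma}

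\begin{proof} Let $\calN$ be a maximal set with mutual distances greater than $r$. A ball of radius $30r$ is a union of $\lambda^{6}$ sets of diameter at most $r$, so it contains at most $\lambda^{6}$ points of $\calN$. The classes can therefore be assigned greedily. \end{proof}

\begin{lemma}\label{pigeonhole} Let $a,z_{1},\ldots,z_{N} \in M$ and $r > 0$. Then there are indices $i < j$ such that the function
\begin{displaymath} h := (d_{z_{j}} - d_{z_{j}}(a)) - (d_{z_{i}} - d_{z_{i}}(a)) \end{displaymath}
satisfies $|h| \leq r$ on $B(a,10r)$. \end{lemma}

\begin{proof} The ball is a union of at most $\lambda^{7}$ non-empty sets of diameter at most $r/4$. Pick a point $p$ in each. Divide $[-10r,10r]$ into $40$ intervals of length $r/2$. For each index $l$, record which interval contains $d_{z_{l}}(p) - d_{z_{l}}(a)$, for every chosen $p$. There are fewer than $N$ possible records, so two indices $i < j$ have the same one. Then $|h(p)| \leq r/2$ for all chosen $p$. Since $h$ is $2$-Lipschitz, the claim follows. \end{proof}

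The assumption on $Y$ will be used through a theorem of Brunel and Sucheston \cite{BS1,BS2}, see also \cite[Section 2]{OR}. It says that a space with an \emph{equal signs additive} basis is finitely representable in every non-superreflexive space. Such a basis is spreading invariant and subadditive. We need the following formulation.

\begin{thm}[Brunel--Sucheston]\label{BS} If a Banach space $Z$ is not superreflexive, there is a norm $\tn{\cdot}$ on the finitely supported real sequences with these properties.
\begin{itemize}
\item[(a)] The norm of a sequence is unchanged when zero entries are inserted or deleted.
\item[(b)] The norm does not increase when two adjacent entries are replaced by their sum.
\item[(c)] Every finite-dimensional space of sequences admits a linear map $R$ into $Z$ with $\tfrac{1}{2}\tn{w} \leq \|Rw\| \leq \tn{w}$.
\end{itemize}
\end{thm}

Let $\Omega$ be a finite set with the uniform probability measure, and let $L \in \N$. We call a set $I \subset \Omega \times \{1,\ldots,L\}$ \emph{admissible} if each section $\{b : (\omega,b) \in I\}$ is an interval of integers, possibly empty.

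\begin{lemma}\label{intervalLemma} Assume that $Y$ is not superreflexive. Then there is a linear map $J$, from the real functions on $\Omega \times \{1,\ldots,L\}$ to $Y^{\ast}$, such that
\begin{equation}\label{Jbounds} \|J\mathbf{1}_{I}\| \leq 1 \text{ for admissible } I, \qquad \text{and} \qquad \E_{\omega} \max_{b} |u(\omega,b)| \leq 8\|Ju\| \text{ for all } u. \end{equation}
\end{lemma}

\begin{proof} Superreflexivity is a self-dual property, see \cite{Pi3}, so Theorem \ref{BS} applies to $Z = Y^{\ast}$. Write $\Omega = \{1,\ldots,m\}$. Given $u$, set $u(\omega,0) := u(\omega,L + 1) := 0$. Let $w(u)$ be the concatenation of the $m$ blocks
\begin{displaymath} \big( u(\omega,b) - u(\omega,b - 1) \big)_{b = 1}^{L + 1}, \qquad \omega = 1,\ldots,m. \end{displaymath}
The entries of each block add up to zero. Let $\kappa > 0$ be the norm of the sequence $(1,-1,\ldots,1,-1)$ with $m$ pairs. Define $Ju := \kappa^{-1}Rw(u)$, where $R$ is given by (c) for the sequences of length $m(L + 1)$.

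If $I$ is admissible, the non-zero entries of $w(\mathbf{1}_{I})$ form at most $m$ consecutive pairs $(1,-1)$. By (a) and (b), $\tn{w(\mathbf{1}_{I})} \leq \kappa$. This is the first inequality.

For the second, choose any $b_{\omega} \in \{0,\ldots,L\}$, and put $c_{\omega} := u(\omega,b_{\omega})$. In block $\omega$, add up the first $b_{\omega}$ entries, and separately the remaining ones. By (a) and (b),
\begin{displaymath} \tn{(c_{1},-c_{1},\ldots,c_{m},-c_{m})} \leq \tn{w(u)}. \end{displaymath}
Deleting a pair $(c_{\omega},-c_{\omega})$ does not increase the norm, again by (a) and (b). A cyclic permutation of the $m$ pairs is a sum of two sequences, each obtained by deleting pairs and inserting zeros. Its norm is therefore at most $2\tn{w(u)}$. Averaging over the $m$ cyclic permutations gives
\begin{displaymath} \kappa \, |\E_{\omega} c_{\omega}| \leq 2\tn{w(u)}, \qquad \text{so} \qquad |\E_{\omega} c_{\omega}| \leq 4\|Ju\|. \end{displaymath}
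Apply this once with $b_{\omega}$ maximising $u(\omega,\cdot)$ on $\{0,\ldots,L\}$, and once with $b_{\omega}$ minimising it. Since $u(\omega,0) = 0$, adding the two estimates finishes the proof. \end{proof}

\section{A random tree of landmarks}\label{treeSection}

Let $r_{k} := 2^{-10k}$. Fix integers $k_{0} \leq k_{1}$ such that for all distinct $x,y \in M$, there is $k \in \{k_{0},\ldots,k_{1}\}$ with
\begin{equation}\label{levelOfPair} 10r_{k} < d(x,y) \leq 10r_{k - 1}. \end{equation}
The numbers $k_{0},\ldots,k_{1}$ are called \emph{levels}. For each level $k$, fix a set $\calN_{k}$ and its classes as in Lemma \ref{netLemma}, with $r = r_{k}$. Put $K := r_{k_{0}}/r_{k_{1}}$. For every level, make the following random choices, all of them uniform and independent:
\begin{itemize}
\item one of the $\lambda^{6}$ classes of $\calN_{k}$, denoted by $\calA_{k}$;
\item a number $s_{k} \in \{2, 2 + \tfrac{1}{K},\ldots,3 - \tfrac{1}{K}\}$.
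\end{itemize}
The probability that $s_{k}$ lies in a given interval of length $\ell \geq 1/K$ is at most $2\ell$.

From these choices we build a finite rooted tree $\calT$. Each node $W$ carries a subset of $M$, also denoted by $W$, and a list of landmarks $z(W) \in M^{N}$. Different nodes may carry the same set. The following property will hold at every stage:
\begin{equation}\label{laminar} \begin{array}{c} \text{each node is contained in its parent, and two nodes are} \\ \text{disjoint unless one of them is a descendant of the other.} \end{array} \end{equation}
Consequently, the nodes containing a given point form a path starting from the root. The root is the set $M$, with an arbitrary fixed list.

We treat the levels in increasing order. Assume that the levels below $k$ have been treated, and write $r := r_{k}$ and $s := s_{k}$. The balls $B = B(a,10r)$ with $a \in \calA_{k}$ are pairwise disjoint. We say that a node $W$ \emph{cuts} $B$ if $B$ meets both $W$ and $M \setminus W$. The ball $B$ is \emph{accepted} if no node of a level below $k$ cuts it. Nothing is done with the other balls.

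Let $B = B(a,10r)$ be accepted. The earlier nodes which meet $B$ are then exactly those which contain $a$, and they all contain $B$. Let $P$ be the last node on this path, and write $z(P) = (z_{1},\ldots,z_{N})$. Let $i < j$ be the lexicographically first pair given by Lemma \ref{pigeonhole}, and let $h$ be the corresponding function. Define
\begin{displaymath} g := sr + h - \tfrac{1}{2}d_{a}, \qquad \gamma_{U} := g_{+}\mathbf{1}_{B}, \qquad \gamma_{V} := (sr - d_{a})_{+}. \end{displaymath}
We add two nodes to the tree:
\begin{itemize}
\item the \emph{exchange node} $U := \{\gamma_{U} > 0\}$, as a child of $P$;
\item the \emph{cone node} $V := \{\gamma_{V} > 0\}$, as a child of $U$.
\end{itemize}
Both carry the list obtained from $z(P)$ by replacing $z_{j}$ with $a$. Both are said to have level $k$ and centre $a$. For $W \in \{U,V\}$ we write $r_{W} := r$ and $B_{W} := B$, and we put $j(V) := j$.

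Let us record the properties of these nodes. Since $|h| \leq r$ on $B$ and $2 \leq s \leq 3$, we have $g > 0$ on $V$, and $\gamma_{U} \leq (4r - \tfrac{1}{2}d_{a})_{+}$. Therefore
\begin{equation}\label{gammaBounds} V \subset U \subset B(a,8r), \qquad 0 \leq \gamma_{W} \leq 4r_{W}, \qquad \Lip(\gamma_{W}) \leq 3, \qquad W \in \{U,V\}. \end{equation}
For the Lipschitz bound on $\gamma_{U}$, note that $g$ is $\tfrac{5}{2}$-Lipschitz, and that for $x \in B$ and $y \notin B$ we have $\gamma_{U}(x) \leq \tfrac{1}{2}(8r - d_{a}(x))_{+} \leq \tfrac{1}{2}d(x,y)$.

Property \eqref{laminar} persists, because the new nodes lie in $B \subset P$, and every earlier node other than $P$ and its ancestors is disjoint from $B$. A point lies in at most two nodes of each level. Finally, the definitions of $h$ and $g$ give the identity on which the construction rests:
\begin{equation}\label{exchange} d_{z_{j}} - \gamma_{U} = d_{z_{i}} + \tfrac{1}{2}d_{a} + \text{const} \qquad \text{on } U. \end{equation}
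Thus, after subtracting $\gamma_{U}$, the landmark $z_{j}$ is no longer needed in $U$.

For distinct $x,y \in M$, let $\calC(x,y)$ be the set of nodes which contain $x$ but not $y$. Let $\calC'(x,y)$ consist of those nodes of $\calC(x,y)$ whose level is not the smallest level occurring in $\calC(x,y)$. The first lemma below holds for every outcome of the random choices.

\begin{lemma}\label{chainLemma} For distinct $x,y \in M$,
\begin{displaymath} \sum_{W \in \calC'(x,y)} r_{W} \leq 2d(x,y) \qquad \text{and} \qquad \sum_{W \in \calC(x,y)} \gamma_{W}(x) \leq 14d(x,y). \end{displaymath}
\end{lemma}

\begin{proof} We may assume that $\calC(x,y)$ is non-empty. Let $W_{0}$ be one of its nodes of smallest level, and let $W \in \calC'(x,y)$. The ball $B_{W}$ was accepted and meets $W_{0}$, so $B_{W} \subset W_{0}$. In particular $y \notin B_{W}$. Since $x$ is within $8r_{W}$ of the centre of $W$, we get $r_{W} < d(x,y)/2$. There are at most two such nodes per level, and the first inequality follows by summing a geometric series.

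At most two nodes of $\calC(x,y)$ lie outside $\calC'(x,y)$. For these, $\gamma_{W}(x) = \gamma_{W}(x) - \gamma_{W}(y) \leq 3d(x,y)$. For the others, we use $\gamma_{W} \leq 4r_{W}$ and the first inequality. \end{proof}

\begin{lemma}\label{probLemma} Let $x \in M$, and let $k$ be a level. With probability at least $\tfrac{1}{2}\lambda^{-6}$, there is a cone node of level $k$ whose centre is within distance $r_{k}$ of $x$. \end{lemma}

\begin{proof} Fix $a' \in \calN_{k}$ with $d(a',x) \leq r_{k}$, and let $B' := B(a',10r_{k})$. The event $a' \in \calA_{k}$ has probability $\lambda^{-6}$, and it is independent of the levels below $k$. So it suffices to show that, with probability at least $1/2$, no node of a lower level cuts $B'$.

Fix a level $l < k$. Condition on $\calA_{l}$ and on all the choices at levels below $l$. This determines which balls of level $l$ are accepted, and also their functions $h$, while $s_{l}$ remains uniformly distributed. If a node of level $l$ meets $B'$, its centre $a$ satisfies $d(a,a') \leq 8r_{l} + 10r_{k} \leq 9r_{l}$. There is at most one such $a \in \calA_{l}$, and then $B' \subset B(a,10r_{l})$.

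If the cone node centred at $a$ cuts $B'$, then $|s_{l}r_{l} - d(a,a')| \leq 10r_{k}$. If the exchange node cuts $B'$, then $g$ takes both a positive and a non-positive value on $B'$, and so
\begin{displaymath} |s_{l}r_{l} + h(a') - \tfrac{1}{2}d(a,a')| = |g(a')| \leq 25r_{k}. \end{displaymath}
These two conditions confine $s_{l}$ to intervals of lengths $20r_{k}/r_{l}$ and $50r_{k}/r_{l}$. Hence a node of level $l$ cuts $B'$ with probability at most $140r_{k}/r_{l}$. The sum of these bounds over $l < k$ is at most $140/1023 < 1/2$. \end{proof}

\section{The test functions}\label{testSection}

In this section the tree $\calT$ is fixed. We write $W^{-}$ for the parent of $W$. The notation $W \prec P$ means that $W$ is a strict descendant of $P$, and $W \preceq P$ also allows $W = P$. The space $\R^{N}$ carries the maximum norm. For a node $W$ with $z(W) = (z_{1},\ldots,z_{N})$, define the $\tfrac{1}{2}$-Lipschitz map
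\begin{displaymath} \Delta_{W} \colon M \to \R^{N}, \qquad \Delta_{W} := (2^{-1}d_{z_{1}},2^{-2}d_{z_{2}},\ldots,2^{-N}d_{z_{N}}). \end{displaymath}
If $W$ is an exchange node with indices $i < j$, let $v_{W} := 2^{-j}e_{j}$, and define a matrix $A_{W}$ by
\begin{displaymath} (A_{W}\xi)_{j} := 2^{i - j}\xi_{i} + \tfrac{1}{2}\xi_{j}, \qquad (A_{W}\xi)_{l} := \xi_{l} \quad \text{for } l \neq j. \end{displaymath}
If $W$ is a cone node, let $v_{W} := 0$, and let $A_{W}$ be the identity. In both cases $A_{W}$ has non-negative entries, and $\|A_{W}\| \leq 1$ because $i < j$. By \eqref{exchange},
\begin{equation}\label{exchangeVector} \Delta_{W^{-}} - \gamma_{W}v_{W} = A_{W}\Delta_{W} + \text{const} \qquad \text{on } W. \end{equation}
For cone nodes this is trivial, since $z(W) = z(W^{-})$.

If $P = W_{0},W_{1},\ldots,W_{m} = W$ is a descending path in $\calT$, put $A_{P,W} := A_{W_{1}} \cdots A_{W_{m}}$. In particular, $A_{P,P}$ is the identity. We now correct $\Delta_{P}$ by all the exchanges which take place below $P$:
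\begin{displaymath} R_{P} := \sum_{W \prec P} \gamma_{W} \, A_{P,W^{-}}v_{W}, \qquad F_{P} := \Delta_{P} - R_{P}. \end{displaymath}
The vectors $A_{P,W^{-}}v_{W}$ have entries in $[0,\tfrac{1}{2}]$, and $R_{P}$ vanishes outside $P$.

\begin{lemma}\label{coherence} If $W \preceq P$, then $F_{P} - A_{P,W}F_{W}$ is constant on $W$. \end{lemma}

\begin{proof} By induction, it is enough to treat a child $W$ of $P$. By \eqref{laminar}, the only nodes $W' \prec P$ which meet $W$ are those with $W' \preceq W$. Thus $R_{P} = \gamma_{W}v_{W} + A_{W}R_{W}$ on $W$. Subtract this from $\Delta_{P}$, and apply \eqref{exchangeVector}. \end{proof}

For a cone node $V$ with $j = j(V)$, we define the \emph{test function}
\begin{displaymath} t_{V} := 2^{-j}\gamma_{V} + (R_{V})_{j}. \end{displaymath}
It vanishes outside $V$. The $j$-th landmark of $V$ is the centre of $V$, so $2^{-j}\gamma_{V} + (\Delta_{V})_{j}$ is constant on $V$. Therefore
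\begin{equation}\label{tOnV} t_{V} = \text{const} - (F_{V})_{j(V)} \qquad \text{on } V. \end{equation}
All strict descendants of $V$ have higher level than $V$, so \eqref{gammaBounds} gives
\begin{equation}\label{tBounds} 2^{-N}\gamma_{V} \leq t_{V} \leq \sum_{W \preceq V} \gamma_{W} \leq 5r_{V}. \end{equation}

Let $S := \{-1,1\}^{N}$. Given real numbers $c = (c_{V})$ indexed by the cone nodes, define
\begin{displaymath} \Lambda_{c}(W,\xi) := \sum_{V \succeq W} c_{V} \, (A_{V,W}\xi)_{j(V)}, \qquad W \in \calT, \: \xi \in \R^{N}, \end{displaymath}
where the sum runs over cone nodes. These numbers control every linear combination of the test functions.

\begin{proposition}\label{LipProp} For all coefficients $c$,
\begin{displaymath} \Lip \Big( \sum_{V} c_{V}t_{V} \Big) \leq 111 \max_{W \in \calT, \, \sigma \in S} |\Lambda_{c}(W,\sigma)|. \end{displaymath}
\end{proposition}

\begin{proof} Denote the maximum by $\Lambda$. By linearity in $\xi$, we have $|\Lambda_{c}(W,\xi)| \leq \Lambda\|\xi\|$ for all $\xi \in \R^{N}$. If $V$ is a cone node, then $A_{V}$ is the identity, and so $c_{V}\sigma_{j(V)} = \Lambda_{c}(V,\sigma) - \Lambda_{c}(V^{-},\sigma)$. Hence
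\begin{equation}\label{cBound} |c_{V}| \leq 2\Lambda. \end{equation}

Fix distinct $x,y \in M$. Let $W$ be the last node which contains both points, and put $\xi := F_{W}(x) - F_{W}(y)$. Every node $W' \prec W$ contains at most one of the two points. Lemma \ref{chainLemma}, applied to $(x,y)$ and to $(y,x)$, gives
\begin{displaymath} \|\xi\| \leq \tfrac{1}{2}d(x,y) + \tfrac{1}{2}\sum_{W' \prec W} |\gamma_{W'}(x) - \gamma_{W'}(y)| \leq 15d(x,y). \end{displaymath}
The cone nodes containing both $x$ and $y$ are those with $V \succeq W$. For them, \eqref{tOnV} and Lemma \ref{coherence} show that $t_{V}(x) - t_{V}(y) = -(A_{V,W}\xi)_{j(V)}$. Consequently,
\begin{equation}\label{commonPart} \Big| \sum_{V \succeq W} c_{V}(t_{V}(x) - t_{V}(y)) \Big| = |\Lambda_{c}(W,\xi)| \leq 15\Lambda \, d(x,y). \end{equation}

Next, consider a cone node $V \in \calC(x,y)$, so that $t_{V}(y) = 0$. Every node $W' \preceq V$ containing $x$ belongs to $\calC(x,y)$. Hence $t_{V}(x) \leq 14d(x,y)$, by \eqref{tBounds} and Lemma \ref{chainLemma}. We use this bound for the cone node of $\calC(x,y) \setminus \calC'(x,y)$, if there is one; there cannot be two. For the cone nodes in $\calC'(x,y)$ we use $t_{V} \leq 5r_{V}$. This yields
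\begin{displaymath} \sum_{V \in \calC(x,y)} t_{V}(x) \leq 14d(x,y) + 10d(x,y) = 24d(x,y). \end{displaymath}
The same holds with $x$ and $y$ interchanged. By \eqref{cBound}, the cone nodes containing exactly one of the two points contribute at most $96\Lambda \, d(x,y)$. Those containing neither contribute nothing. Together with \eqref{commonPart}, this proves the proposition. \end{proof}

\section{Randomised rounding and the case of finite spaces}\label{finiteSection}

The last step is to write $\Lambda_{c}$ as an average of step functions, in such a way that each test function contributes a bounded number of steps. For the moment, the tree $\calT$ is still fixed.

Let $W$ be a node other than the root, and let $\sigma \in S$. Since $\|A_{W}\sigma\| \leq 1$, there is a random element $\pi_{W}(\sigma) \in S$ with mean $A_{W}\sigma$: its $l$-th coordinate equals $1$ with probability $(1 + (A_{W}\sigma)_{l})/2$. Choose all these coordinates independently, for all $l$, $W$ and $\sigma$. The probabilities involved are rational.

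Each outcome turns $\calT \times S$ into a forest, in which the parent of $(W,\sigma)$ is $(W^{-},\pi_{W}(\sigma))$. Let $I(P,\tau)$ be the set consisting of the vertex $(P,\tau)$ and all its descendants. Number the vertices of the forest by $1,2,\ldots$ in depth-first order. Then every set $I(P,\tau)$ is an interval. For a cone node $V$, define a random function on the vertices by
\begin{equation}\label{uV} u_{V} := \sum_{\tau \in S} \tau_{j(V)}\mathbf{1}_{I(V,\tau)}. \end{equation}

\begin{lemma}\label{roundingLemma} For all coefficients $c$,
\begin{displaymath} \Lip \Big( \sum_{V} c_{V}t_{V} \Big) \leq 111 \, \E \max_{\calT \times S} \Big| \sum_{V} c_{V}u_{V} \Big|. \end{displaymath}
\end{lemma}

\begin{proof} Fix $(W,\sigma)$. If $W \not\preceq V$, then $u_{V}(W,\sigma) = 0$. Otherwise, let $V = W_{0},\ldots,W_{m} = W$ be the descending path. The vertex $(W,\sigma)$ lies in $I(V,\tau)$ for exactly one $\tau$, namely
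\begin{displaymath} \tau = \pi_{W_{1}} \circ \cdots \circ \pi_{W_{m}}(\sigma). \end{displaymath}
The maps $\pi_{W_{1}},\ldots,\pi_{W_{m}}$ are independent, so $\E\tau = A_{V,W}\sigma$. Therefore
\begin{displaymath} \E \sum_{V} c_{V}u_{V}(W,\sigma) = \Lambda_{c}(W,\sigma), \end{displaymath}
and the lemma follows from Proposition \ref{LipProp}. \end{proof}

\begin{proof}[Proof of Theorem \ref{mainGeneral}] Consider the experiment of first making the random choices of Section \ref{treeSection}, with outcome $\theta$, and then performing the rounding above in the resulting tree. It has finitely many outcomes, all with rational probabilities. It can thus be realised on a finite set $\Omega$ with the uniform measure. We write $\theta(\omega)$ for the first stage of $\omega \in \Omega$.

Choose $L$ so large that every forest has at most $L$ vertices. Using the depth-first numbering, we regard the functions \eqref{uV} as functions $u_{V}^{\omega}$ on $\{1,\ldots,L\}$, extended by zero. Let $J$ be given by Lemma \ref{intervalLemma}.

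Let $c = (c_{\theta,V})$ be a family of real numbers, where $V$ ranges over the cone nodes of the tree determined by $\theta$. Define
\begin{displaymath} \varphi_{c} := \E_{\theta} \sum_{V} c_{\theta,V} \, t_{V}^{\theta} \qquad \text{and} \qquad u_{c}(\omega,b) := \sum_{V} c_{\theta(\omega),V} \, u_{V}^{\omega}(b). \end{displaymath}
Both depend linearly on $c$. Apply Lemma \ref{roundingLemma} for each $\theta$, take the average, and use \eqref{Jbounds}:
\begin{equation}\label{keyEstimate} \Lip(\varphi_{c}) \leq 111 \, \E_{\omega} \max_{b} |u_{c}(\omega,b)| \leq 888 \, \|Ju_{c}\|. \end{equation}

Let $Z \subset Y^{\ast}$ be the finite-dimensional space of all the vectors $Ju_{c}$. The natural map $Y \to Z^{\ast}$ has the inclusion $Z \to Y^{\ast}$ as its adjoint, so $Z^{\ast}$ is isometric to a quotient of $Y$. Fix $x_{0} \in M$, and define $f \colon M \to Z^{\ast}$ by
\begin{displaymath} \langle f(x),Ju_{c} \rangle := \varphi_{c}(x) - \varphi_{c}(x_{0}). \end{displaymath}
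By \eqref{keyEstimate}, the map $f$ is well defined and $888$-Lipschitz.

For the lower bound, fix distinct $x,y \in M$, and let $k$ be as in \eqref{levelOfPair}. Call $\theta$ \emph{good} if its tree has a cone node $V(\theta)$ of level $k$ centred within $r_{k}$ of $x$. In that case $\gamma_{V(\theta)}(x) \geq r_{k}$ and $y \notin V(\theta)$. By \eqref{tBounds},
\begin{displaymath} t_{V(\theta)}^{\theta}(x) - t_{V(\theta)}^{\theta}(y) \geq 2^{-N}r_{k} \geq 2^{-N} \frac{d(x,y)}{10240}. \end{displaymath}
Set $c_{\theta,V(\theta)} := 1$ for good $\theta$, and let all the other coefficients be zero. Lemma \ref{probLemma} gives
\begin{displaymath} \varphi_{c}(x) - \varphi_{c}(y) \geq \frac{d(x,y)}{20480 \, \lambda^{6} \, 2^{N}}. \end{displaymath}
For each $\omega$, the function $u_{c}(\omega,\cdot)$ is either zero, or a sum of $2^{N - 1}$ indicators of intervals minus another such sum. Thus $u_{c}$ is a signed sum of $2^{N}$ indicators of admissible sets, and $\|Ju_{c}\| \leq 2^{N}$ by \eqref{Jbounds}. It follows that
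\begin{displaymath} \|f(x) - f(y)\| \geq \frac{d(x,y)}{20480 \, \lambda^{6} \, 4^{N}}. \end{displaymath}
Since $888 \cdot 20480 < 2 \cdot 10^{7}$, a multiple of $f$ is the desired embedding. \end{proof}

\section{Extension to infinite spaces and group actions}\label{extensions}

Fix $q \in (1,\infty) \setminus \{2\}$, and put $q_{0} := \min\{q,2\}$ and $q_{1} := \max\{q,2\}$. We will use two known theorems.
\begin{itemize}
\item There is a non-reflexive Banach space $Y$ of type $q_{0}$ and cotype $q_{1}$. This is due to Pisier and Xu \cite{PX}, see also \cite{Pi3}. The examples are real interpolation spaces between $\ell^{\infty}$ and the sequences of bounded variation.
\item If $Y$ has type larger than $1$ and cotype $q_{1}$, then $Y^{\ast}$ has type $q_{1}' = q_{1}/(q_{1} - 1)$. This follows from Pisier's $K$-convexity theorem \cite{Pi2}.
\end{itemize}

\begin{proposition}\label{X0} There is a separable reflexive space $X_{0}$ of type $q_{0}$ and cotype $q_{1}$ in which every finite $\lambda$-doubling metric space embeds with distortion $2D(\lambda)$, for every $\lambda$. \end{proposition}

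\begin{proof} Let $Y$ be the space of Pisier and Xu. All quotients of $Y$ have type $q_{0}$ with a common constant. Their duals are subspaces of $Y^{\ast}$, so they have type $q_{1}'$ with a common constant. By duality, all quotients of $Y$ have cotype $q_{1}$ with a common constant.

Choose a sequence of finite-dimensional quotients of $Y$ such that every finite-dimensional quotient is $2$-isomorphic to one of them. This is possible because the Banach--Mazur compacta are separable. Let $X_{0}$ be the $\ell^{2}$-sum of the sequence. It is separable and reflexive. It has type $q_{0}$ and cotype $q_{1}$ by Minkowski's inequality, since $q_{0} \leq 2 \leq q_{1}$. The embeddings are provided by Theorem \ref{mainGeneral}. \end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Let $X$ be the ultrapower of $X_{0}$ along a free ultrafilter on $\N$. It has the same type and cotype as $X_{0}$. A $\lambda$-doubling space $M$ is separable, so let $x_{1},x_{2},\ldots$ be a dense sequence in $M$. Choose embeddings $f_{m} \colon \{x_{1},\ldots,x_{m}\} \to X_{0}$ with distortion $2D(\lambda)$ and $f_{m}(x_{1}) = 0$, and put $f_{m}(x_{i}) := 0$ for $i > m$. The map sending $x_{i}$ to the class of $(f_{m}(x_{i}))_{m \in \N}$ in $X$ has distortion $2D(\lambda)$. It extends to $M$ by continuity. \end{proof}

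Ostrovskii \cite{Os} proved that a locally finite metric space embeds bi-Lipschitzly in a Banach space as soon as its finite subsets embed there with bounded distortion. Hence every locally finite doubling space embeds in the reflexive space $X_{0}$ itself. This applies to finitely generated groups of polynomial growth. They are virtually nilpotent by Gromov's theorem \cite{Gr}, and therefore doubling in their word metrics.

For groups, the embedding can also be made equivariant. The argument is the usual averaging with an invariant mean, compare \cite{AMM,NP}.

\begin{cor} Let $G$ be a Carnot group with a left-invariant homogeneous metric, or a finitely generated group of polynomial growth with a word metric. Then $G$ acts by affine isometries on a Banach space of type $q_{0}$ and cotype $q_{1}$, in such a way that some orbit map is a bi-Lipschitz embedding. \end{cor}

\begin{proof} Let $f \colon G \to X$ be given by Theorem \ref{main}. The group $G$ is virtually nilpotent, so there is a right-invariant mean $\mathfrak{m}$ on all bounded real functions on $G$. Equip the bounded functions $u \colon G \to X$ with the seminorm $\mathfrak{m}(\|u\|^{2})^{1/2}$, and let $\tilde{X}$ be the associated Banach space. By Minkowski's inequality, $\tilde{X}$ has type $q_{0}$ and cotype $q_{1}$. The formula
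\begin{displaymath} (g \cdot u)(x) := u(xg) + f(xg) - f(x) \end{displaymath}
defines an action by affine isometries. Finally, $g \cdot 0 - g' \cdot 0$ is the function $x \mapsto f(xg) - f(xg')$, whose values all have norm comparable to $d(g,g')$. \end{proof}

\section{Application: Dorronsoro and Poincar\'e inequalities in Banach spaces}\label{HvsVSection}

Let $X$ be a Banach space, and let $f \colon \He^{n} \to X$ be smooth and compactly supported. Define
\begin{displaymath} \beta_{f}(B(x,r)) := \inf_{A} \fint_{B(x,r)} \|f(y) - A(y)\| \, dy, \end{displaymath}
where $A$ ranges over the $X$-valued affine maps which do not depend on the last variable. For exponents $1 \leq p,s < \infty$, we consider the Dorronsoro inequality
\begin{equation}\label{Dorr} \left( \int_{\He^{n}} \left( \int_{0}^{\infty} \left[ \tfrac{1}{r}\beta_{f}(B(x,r)) \right]^{s} \, \frac{dr}{r} \right)^{p/s} dx \right)^{1/p} \leq C\|\nabla_{\He}f\|_{L^{p}} \end{equation}
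and the vertical vs.\ horizontal Poincar\'e inequality
\begin{equation}\label{HvsV} \left( \int_{0}^{\infty} \left( \int_{\He^{n}} \left[ \frac{\|f(x) - f(x \cdot (\mathbf{0},t))\|}{\sqrt{t}} \right]^{p} dx \right)^{s/p} \frac{dt}{t} \right)^{1/s} \leq C\|\nabla_{\He}f\|_{L^{p}}. \end{equation}
For $X = \R$ and $s = 2$, F\"assler and Orponen \cite{FO} prove \eqref{Dorr} for $1 < p < \infty$, and deduce \eqref{HvsV} for $1 < p \leq 2$. Lafforgue and Naor \cite[Theorem 2.1]{LN} prove \eqref{HvsV} on $\He^{1}$ when $s \geq 2$, $1 < p \leq s$, and $X$ satisfies
\begin{equation}\label{convexity} \Big\| \frac{u + v}{2} \Big\|^{s} + \eta \Big\| \frac{u - v}{2} \Big\|^{s} \leq \frac{\|u\|^{s} + \|v\|^{s}}{2}, \qquad u,v \in X, \end{equation}
for some $\eta > 0$. Their constant depends only on $p$, $s$ and $\eta$.

\begin{thm}\label{characterisation} The following are equivalent for a Banach space $Y$.
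\begin{itemize}
\item[(i)] $Y$ is superreflexive.
\item[(ii)] There are $p$, $s$ and $C$ such that \eqref{HvsV} holds on $\He^{1}$ for every quotient $X$ of $Y$.
\item[(iii)] The finite subsets of $\He^{1}$ do not embed in quotients of $Y$ with bounded distortion.
\item[(iv)] For some $\lambda$, the finite $\lambda$-doubling spaces do not embed in quotients of $Y$ with bounded distortion.
\end{itemize}
\end{thm}

\begin{thm}\label{failure} Let $1 < q < \infty$, $q \neq 2$. There is a separable reflexive Banach space of type $\min\{q,2\}$ and cotype $\max\{q,2\}$ in which both \eqref{Dorr} and \eqref{HvsV} fail, for all $n$, $p$, $s$ and $C$. \end{thm}

Both proofs use a routine smoothing of embeddings of nets.

\begin{lemma}\label{smoothing} Let $D \geq 1$ and $0 < \epsilon < 1/(100D)$. Let $\calN$ be a maximal $\epsilon$-separated subset of $B(0,5) \subset \He^{n}$, and assume that $\calN$ embeds in $X$ with distortion $D$. Then there is a smooth compactly supported $f \colon \He^{n} \to X$ with $\|\nabla_{\He}f\|_{L^{p}} \lesssim D$, for which the left hand sides of \eqref{Dorr} and \eqref{HvsV} are
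\begin{displaymath} \gtrsim \Big( \log \frac{1}{32D\epsilon} \Big)^{1/s}. \end{displaymath}
The implicit constants depend only on $n$, $p$ and $s$. \end{lemma}

\begin{proof} Let $F \colon \calN \to X$ be the embedding, translated so that $\|F\| \leq 10D$. Take a smooth partition of unity $\{\phi_{a}\}_{a \in \calN}$ on $B(0,5)$, with $\phi_{a}$ supported in $B(a,2\epsilon)$ and $|\nabla_{\He}\phi_{a}| \lesssim 1/\epsilon$. The supports have bounded overlap. Put $\tilde{f} := \sum_{a} \phi_{a}F(a)$. If $x \in B(0,4)$ and $a(x) \in \calN$ is a nearest point, then
\begin{displaymath} \|\tilde{f}(x) - F(a(x))\| \leq 3D\epsilon, \qquad \|\nabla_{\He}\tilde{f}(x)\| = \Big\| \sum_{a} \nabla_{\He}\phi_{a}(x) \, (F(a) - F(a(x))) \Big\| \lesssim D. \end{displaymath}
Let $f := \chi\tilde{f}$, where $\chi$ is a fixed smooth function which equals $1$ on $B(0,3)$ and is supported in $B(0,4)$. Then $\|\nabla_{\He}f\|_{L^{p}} \lesssim D$. Moreover, for $x,y \in B(0,3)$ with $d(x,y) \geq 16D\epsilon$,
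\begin{equation}\label{lower} \|f(x) - f(y)\| \geq d(x,y) - 8D\epsilon \geq \tfrac{1}{2}d(x,y). \end{equation}
The distance from $x$ to $x \cdot (\mathbf{0},t)$ is a constant multiple of $\sqrt{t}$. So the claim about \eqref{HvsV} follows by integrating \eqref{lower} over $x \in B(0,1)$, and over those $t$ for which this distance lies in $[16D\epsilon,1]$.

For \eqref{Dorr}, let $x \in B(0,1)$ and $32D\epsilon \leq r \leq 1$. Choose $t$ with $d(0,(\mathbf{0},t)) = r/2$. If $y \in B(x,r/2)$ and $y' := y \cdot (\mathbf{0},t)$, then $y' \in B(x,r)$, and $A(y) = A(y')$ for every map $A$ in the definition of $\beta_{f}$. By \eqref{lower},
\begin{displaymath} \frac{r}{4} \leq \|f(y) - A(y)\| + \|f(y') - A(y')\|. \end{displaymath}
Averaging over $y$ gives $\beta_{f}(B(x,r)) \gtrsim r$. It remains to integrate in $r$ and $x$. \end{proof}

\begin{proof}[Proof of Theorem \ref{characterisation}] Assume (i). By Pisier's renorming theorem \cite{Pi1}, $Y$ has an equivalent norm satisfying \eqref{convexity} for some $s \geq 2$ and $\eta > 0$. Inequality \eqref{convexity} passes to quotients, as one sees by choosing almost optimal representatives of $u$ and $v$. Thus (ii) follows from the theorem of Lafforgue and Naor.

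If (iii) fails, then Lemma \ref{smoothing} applies with a fixed $D$, arbitrarily small $\epsilon$, and suitable quotients of $Y$. Hence (ii) fails. Next, (iii) implies (iv), because $\He^{1}$ is doubling. Finally, (iv) implies (i) by Theorem \ref{mainGeneral}. \end{proof}

\begin{proof}[Proof of Theorem \ref{failure}] Take the space $X_{0}$ of Proposition \ref{X0}. For each $n$, the finite subsets of $\He^{n}$ embed in $X_{0}$ with a common distortion $D$. Now let $\epsilon \to 0$ in Lemma \ref{smoothing}. \end{proof}

\end{document}
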